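\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fib}{\operatorname{Fib}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Surface bundles fiber in at most exponentially many ways}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a surface bundle over a surface with Euler characteristic $4d$ has at most $2^{2d+3}$ fiberings, so that the maximal number of fiberings has exponential growth. We also show that every positive integer is the number of fiberings of some bundle, and obtain an exponential bound in the theorem of de Franchis and Severi.
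\end{abstract}

\maketitle

\section{Introduction}

A fibering of a closed oriented $4$-manifold $E$ is a smooth bundle map $p\colon E\to B$ whose base and fiber are closed, connected, orientable surfaces of genus at least two. Two fiberings are counted as the same if they have the same kernel in $\pi_1(E)$, and $\Fib(E)$ denotes the number of fiberings. If the fiber has genus $g$ and the base has genus $h$, then $\chi(E)=4d$, where $d=(g-1)(h-1)$. In this note, we prove that $\Fib(E)\le 2^{2d+3}$, and that $\Fib(E)$ takes every positive integer value. We also construct bundles of nonzero signature with arbitrarily many fiberings.

Products of surfaces have two fiberings, as do the manifolds of Atiyah \cite{Ati} and Kodaira \cite{Kod}. Johnson \cite{Joh} showed that $\Fib(E)$ is always finite. Salter \cite{Sal} found the first bundles with more than two fiberings. His examples have signature zero, and the number of their fiberings grows like $2^{d/6}$. He also proved the upper bound
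\begin{equation}\label{eq:salter}
\Fib(E)\le \sigma_0(d)(d+1)^{2d+6},
\end{equation}
where $\sigma_0(d)$ is the number of divisors of $d$. Chen \cite{Che} proved that $\Fib(E)=2$ for the Atiyah--Kodaira manifold, and that $\Fib(E)=4$ for one of Salter's examples. This work left open whether the maximal number of fiberings grows exponentially or faster, which numbers of fiberings occur, and whether a bundle of nonzero signature can have three fiberings. See Margalit \cite{Mar} for a discussion of problems on multiple fiberings. The three questions are answered in Theorem \ref{thm:main}, Corollary \ref{cor:exact}, and Proposition \ref{prop:signature}, respectively.

The upper bound follows from an inequality valid for all finitely generated groups, Theorem \ref{thm:kraft}, which also bounds the number of fibrations of a compact K\"ahler manifold. A related count shows that a compact Riemann surface of genus $g$ has at most $2^{14(g-1)}$ holomorphic quotients of genus at least two. The best earlier bounds known to us have size $\exp(O(g\log g))$, see Remark \ref{rem:franchis}.

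Our approach comes from the classification of epimorphisms from pure braid groups to free groups by Cohen, Falk, and Randell \cite[\S 3]{CFR}. They replace an epimorphism $f\colon G\to\Gamma$ by the subspace $f^*H^1(\Gamma)$ of $H^1(G)$. They then recover $f$ from this subspace, using the fact that commuting elements of $\Gamma$ lie in a cyclic subgroup. The same two tools give the classification in Section \ref{sec:epi}. For a general bundle no list of the subspaces is available, and in Section \ref{sec:count} we count them instead, by following them through towers of double covers.

\section{Fiberings of groups}

Call $\Gamma$ a \emph{base group} if it is a nonabelian free group of finite rank, or the fundamental group of a closed orientable surface of genus at least two. We use the following standard properties of such a group.
\begin{itemize}
\item[(B1)] A nontrivial, finitely generated, normal subgroup of $\Gamma$ has finite index.
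\item[(B2)] The centralizer of a nontrivial element is an infinite cyclic group $C$. It is the unique maximal cyclic subgroup containing that element, and $C\cap \gamma C\gamma^{-1}=1$ for $\gamma\notin C$.
\item[(B3)] A subgroup of index $m$ is a base group with first Betti number $b_1(\Gamma)+(m-1)|\chi(\Gamma)|$.
\end{itemize}

Let $G$ be a finitely generated group. A \emph{fibering} of $G$ is a finitely generated normal subgroup $N$ for which $G/N$ is a base group. Since surfaces of positive genus are aspherical, a fibering of a $4$-manifold $E$ with fiber $F$ gives a fibering $N\cong\pi_1(F)$ of $\pi_1(E)$. The next observation is well known, compare \cite{Joh}.

\begin{proposition}\label{prop:index}
If $N$ and $N'$ are distinct fiberings of $G$, then $NN'$ has finite index in $G$.
\end{proposition}
\begin{proof}
The image of $N'$ in $G/N$ is finitely generated and normal. By (B1), it has finite index unless $N'\subset N$. In the latter case, $N/N'$ is a finitely generated normal subgroup of infinite index in $G/N'$, so $N=N'$.
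\end{proof}

Let $N$ be any normal subgroup of $G$ for which $G/N$ is a base group, and let $H$ be a subgroup of finite index containing $N$. Identify $H^1(H;\Z)$ with $\Hom(H,\Z)$, and set
\[
V_N(H)=\{a\in H^1(H;\Z)\mid a(N)=0\}\cong H^1(H/N;\Z).
\]
This is a direct summand of $H^1(H;\Z)$. If $N$ and $N'$ are distinct fiberings, then $V_N(G)\cap V_{N'}(G)=0$ by Proposition \ref{prop:index}. Thus a fibering is determined by its subspace, as in \cite{CFR}.

Define the \emph{excess} of $N$ by
\[
e(N)=\sup_H\,\bigl(b_1(H)-b_1(H/N)\bigr),
\]
where $H$ ranges over the subgroups of finite index containing $N$. Since $V_N(H)$ is the kernel of the restriction $H^1(H;\Z)\to H^1(N;\Z)$, we have
\begin{equation}\label{eq:excess}
e(N)\le b_1(N).
\end{equation}

\section{Epimorphisms to surface groups}\label{sec:epi}

We construct a family of bundles, exhibit a number of fiberings of each, and then show that there are no others. The bundles are section sums, as in \cite{Sal}. The new feature is that the pieces are arranged in a cycle and glued using a mapping class of infinite order.

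Let $B$ be a closed oriented surface of even genus $h\ge2$. Write $B=B'\cup B''$, where the two halves have genus $h/2$ and meet along a circle. Let $\iota$ be an orientation-reversing involution which exchanges the halves and turns this circle through half a revolution. (Take the antipodal map of a centrally symmetric surface in $\mathbb R^3$.) Let $\psi$ be a diffeomorphism supported in the interior of $B'$ which acts on $H_1(B')$ by a direct sum of copies of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Set $\phi=\iota\circ\psi$.

The diffeomorphism $\phi$ reverses orientation and has no fixed points. Its square acts on $H_1(B')$ by $\psi_*$, and on $H_1(B'')$ by a conjugate of $\psi_*$. Consequently,
\begin{equation}\label{eq:roots}
\text{no eigenvalue of $\phi^*$ on $H^1(B;\C)$ is a root of unity.}
\end{equation}

The graphs $\Delta_-=\{(x,x)\}$ and $\Delta_+=\{(x,\phi(x))\}$ are disjoint in $B\times B$. Identify each with $B$ by the coordinate $x$. Their normal bundles are $TB$ and $\phi^*TB$, with Euler numbers $2-2h$ and $2h-2$. Choose disjoint closed tubular neighborhoods of the two graphs. Both coordinate projections of $B\times B$ restrict to diffeomorphisms on each graph. So, by the uniqueness of tubular neighborhoods, each projection may be altered by an isotopy, fixed on the graphs and supported near them, to make it constant on the normal discs. Call the altered first and second projections $\varpi_0$ and $\varpi_1$.

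Let $M$ be the complement of slightly smaller open tubular neighborhoods. Its boundary components $\partial_-M$ and $\partial_+M$ are circle bundles over $B$. For $\epsilon\in\{0,1\}$, the map $\varpi_\epsilon\colon M\to B$ is a bundle whose fiber is a copy of $B$ with two discs removed. It sends the circle of $\partial_-M$ over $x$ to $x$, and the circle of $\partial_+M$ over $x$ to $\phi^\epsilon(x)$.

Since the two Euler numbers are opposite, every diffeomorphism of $B$ is covered by a bundle isomorphism $\partial_+M\to\partial_-M$ which reverses the orientation of the total space. Fix integers $n\ge1$ and $0\le r\le n$, and take copies $M_1,\dots,M_n$ of $M$. For $v<n$, glue $\partial_+M_v$ to $\partial_-M_{v+1}$ by such an isomorphism covering the identity. Glue $\partial_+M_n$ to $\partial_-M_1$ by one covering $\phi^r$. The result is a closed oriented $4$-manifold $E_{n,r}$.

For $\epsilon=(\epsilon_1,\dots,\epsilon_n)\in\{0,1\}^n$ with $\sum\epsilon_v=r$, define $p_\epsilon\colon E_{n,r}\to B$ by
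\begin{equation}\label{eq:maps}
p_\epsilon=\phi^{\epsilon_1+\dots+\epsilon_{v-1}}\circ \varpi_{\epsilon_v}\quad\text{on $M_v$.}
\end{equation}
These formulas agree along the glued boundaries. At the last one, this is the condition $\sum\epsilon_v=r$. Thus $p_\epsilon$ is a submersion, and hence a bundle. Its fiber is a cycle of $n$ twice-holed copies of $B$, and has genus $nh+1$. In particular,
\begin{equation}\label{eq:euler}
\chi(E_{n,r})=4nh(h-1).
\end{equation}
The fundamental group of a fiber of $\varpi_0$ in $M_v$ is killed by $p_\epsilon$ if $\epsilon_v=0$, and maps onto $\pi_1(B)$ if $\epsilon_v=1$. So the fiberings $p_\epsilon$ are pairwise distinct.

\begin{theorem}\label{thm:classify}
Let $q\colon\pi_1(E_{n,r})\to\Gamma$ be an epimorphism with finitely generated kernel, where $\Gamma$ is the fundamental group of a closed orientable surface of genus at least two. Then $q$ has the same kernel as one of the maps $(p_\epsilon)_*$. Consequently, $\Fib(E_{n,r})=\binom nr$.
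\end{theorem}
\begin{proof}
Let $Y$ be one of the $n$ glued boundaries, and let $z\in\pi_1(Y)$ be the class of a circle fiber. Then $z$ is central, and it has finite order in $H_1(Y;\Z)$ since the Euler number is nonzero. If $q(z)\ne1$, then $q(\pi_1(Y))$ is infinite cyclic by (B2). But every homomorphism $\pi_1(Y)\to\Z$ kills $z$. Hence $q(z)=1$.

Collapsing all these circles turns $E_{n,r}$ into a cycle of $n$ copies of $B\times B$, glued along the graphs. By van Kampen's theorem, $q$ factors through the fundamental group $\bar G$ of this space, and we continue to write $q$ for the induced map. Its kernel is again finitely generated. Let $\Pi=\pi_1(B)$, and let $\varphi$ be an automorphism of $\Pi$ induced by $\phi$. Then $\bar G$ is the fundamental group of a cycle of groups. It is generated by copies $G_1,\dots,G_n$ of $\Pi\times\Pi$ and an element $t$, with relations
\begin{equation}\label{eq:relations}
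\begin{aligned}
(\gamma,\varphi\gamma)_v&=(\gamma,\gamma)_{v+1}\qquad(1\le v<n),\\
t\,(\gamma,\varphi\gamma)_n\,t^{-1}&=(\varphi^r\gamma,\varphi^r\gamma)_1,
\end{aligned}
\end{equation}
for all $\gamma\in\Pi$.

If both factors of $G_v$ have nontrivial image, then $q(G_v)$ is cyclic by (B2). So if $q(G_v)$ is not cyclic, then $q$ kills exactly one factor. In that case, the two edge groups in $G_v$ have the same image as $G_v$, since each of them surjects onto both factors. The neighboring vertex groups then have noncyclic image as well. Thus either all of the groups $q(G_v)$ are cyclic, or none is.

Suppose that all are cyclic. If every edge group has nontrivial image, then (B2) and \eqref{eq:relations} place all of the $q(G_v)$, and then $q(t)$, in a single cyclic subgroup. This contradicts the surjectivity of $q$. Otherwise, deleting the edges with trivial image cuts the cycle into arcs. By (B2), the group carried by each arc has cyclic image. So $q$ factors through an epimorphism $\bar G\to\Phi$, where $\Phi$ is the free product of these images and one further infinite cyclic group, corresponding to the loop in the graph. The group $\Phi$ is free, and the kernel of $\Phi\to\Gamma$ is finitely generated and of infinite index. By (B1), $\Phi\cong\Gamma$, which is impossible since $\Gamma$ is not free.

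Therefore no $q(G_v)$ is cyclic. Set $\epsilon_v=0$ if $q|_{G_v}$ factors through the first factor, and $\epsilon_v=1$ if it factors through the second. Let $c_v\colon\Pi\to\Gamma$ be the induced map, and put $s=\sum\epsilon_v$ and $\tau=q(t)$. The relations \eqref{eq:relations} become
\begin{equation}\label{eq:closing}
c_{v+1}=c_v\circ\varphi^{\epsilon_v},\qquad
\tau\,c_1(\varphi^s\gamma)\,\tau^{-1}=c_1(\varphi^r\gamma).
\end{equation}
So $\Gamma$ is generated by $c_1(\Pi)$ and $\tau$, and $\tau$ normalizes $c_1(\Pi)$. By (B1), $c_1(\Pi)$ has finite index in $\Gamma$. It follows that the subspace $c_1^*H^1(\Gamma;\C)$ of $H^1(B;\C)$ is nonzero. By \eqref{eq:closing}, the maps $(\phi^*)^s$ and $(\phi^*)^r$ agree on this subspace. Hence $s=r$, by \eqref{eq:roots}.

Now \eqref{eq:closing} says that $\tau$ centralizes the noncyclic group $c_1(\Pi)$, so $\tau=1$. Thus $q=c_1\circ q_\epsilon$, where $q_\epsilon\colon\bar G\to\Pi$ kills $t$, and is given on $G_v$ by the projection selected by $\epsilon_v$ followed by $\varphi^{\epsilon_1+\dots+\epsilon_{v-1}}$. The map $q_\epsilon$ is onto, so the kernel of $c_1$ is finitely generated. This kernel has infinite index, and is therefore trivial. Hence $\ker q=\ker q_\epsilon$ depends only on $\epsilon$. Since $(p_\epsilon)_*$ gives rise to the same vector $\epsilon$, it has the same kernel as $q$.
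\end{proof}

Taking $h=2$ and $r=1$, we obtain the following.

\begin{corollary}\label{cor:exact}
For every $n\ge1$, there is a bundle with base of genus $2$ and fiber of genus $2n+1$ whose total space has exactly $n$ fiberings.
\end{corollary}

The construction may be modified to change the signature.

\begin{proposition}\label{prop:signature}
For every $m\ge 1$, there is a closed oriented $4$-manifold of nonzero signature with at least $m$ fiberings.
\end{proposition}
\begin{proof}
For large $g$, the signature defines a nonzero homomorphism on the second homology of the mapping class group of a closed surface of genus $g$, see Meyer \cite{Mey}. By Harer \cite{Har}, the second homology of the mapping class group with one boundary component surjects onto this group. So there is a surface bundle $E_0\to B$ of nonzero signature which has a section with trivial normal bundle. Adding handles to the base, we may assume that its genus $h$ is even.

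Choose a nonseparating curve $c$ in the interior of $B'$, and a retraction $\rho\colon B'\to c$ which is constant on the boundary. Extend $\rho$ over $B''$ by $\rho\circ\phi$. Let $R$ be a rotation of $c$ without fixed points, and set $\theta=R\circ\rho$. If $\theta(x)=x$, then $x\in c$ and $R(x)=x$. If $\theta(x)=\phi(x)$, then $\phi(x)\in c$, so $\rho(x)=\phi(x)$ is fixed by $R$. Neither can happen. The graph $\Sigma$ of a smooth approximation to $\theta$ is therefore disjoint from $\Delta_-$ and $\Delta_+$. Its normal bundle $\theta^*TB$ is trivial, since $\theta$ has degree zero.

Carry out the construction of $E_{m+1,1}$ with all neighborhoods disjoint from $\Sigma$, and view $\Sigma$ as a surface in $M_1$. The $m$ fiberings $p_\epsilon$ with $\epsilon_1=0$ coincide on $M_1$, and $\Sigma$ is a section of each. Remove fiberwise neighborhoods $B\times D^2$ of $\Sigma$ and of the section of $E_0$, and glue the boundaries by an orientation-reversing bundle map over $B$. All $m$ fiberings extend to the resulting manifold $E$. They remain distinct, as one sees in $M_2,\dots,M_{m+1}$.

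The neighborhoods of $\Delta_-$ and $\Delta_+$ have opposite signatures, so $M$ has signature zero, as does $B\times D^2$. By Novikov additivity, $E$ has the same signature as $E_0$.
\end{proof}

\section{Surface bundles fiber in at most exponentially many ways}\label{sec:count}

Let $G$ be a finitely generated group. We define \emph{towers} $G=G_0>G_1>\dots>G_k$, in which each group has index two in the previous one, by induction on the length $k$.

Set $L_0=H^1(G;\Z)$. For $j\ge1$, conjugation by an element of $G_{j-1}\smallsetminus G_j$ induces an involution of $H^1(G_j;\Z)$. Let $L_j$ be the group of classes which this involution sends to their negatives. It is a direct summand of $H^1(G_j;\Z)$. So distinct nonzero elements of $L_j/2L_j$ give distinct epimorphisms $G_j\to\Z/2\Z$. In a tower, $G_{j+1}$ is required to be the kernel of one of these epimorphisms.

Let $\ell_j$ be the rank of $L_j$. The invariant part of $H^1(G_j;\Q)$ is $H^1(G_{j-1};\Q)$, by transfer. Therefore
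\begin{equation}\label{eq:telescope}
\ell_0+\ell_1+\dots+\ell_j=b_1(G_j).
\end{equation}
Define the \emph{weight} of a tower of length $k\ge1$ to be $2^{-b_1(G_{k-1})}$. The tower of length zero has weight $1$.

\begin{proposition}\label{prop:weights}
For each $k$, the towers of length $k$ have total weight at most $1$.
\end{proposition}
\begin{proof}
A tower of length $k$ and weight $w$ extends in $2^{\ell_k}-1$ ways. By \eqref{eq:telescope}, each extension has weight $2^{-\ell_k}w$. So the total weight does not increase with $k$.
\end{proof}

\begin{theorem}\label{thm:kraft}
Let $G$ be a finitely generated group. Let $\mathcal N$ be a set of normal subgroups such that $G/N$ is a base group for each $N\in\mathcal N$, and $NN'$ has finite index in $G$ for all distinct $N,N'\in\mathcal N$. Then
\[
\sum_{N\in\mathcal N}2^{-e(N)}\le 4.
\]
If every $G/N$ is a closed surface group, the sum is at most $2$.
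\end{theorem}
\begin{proof}
We may assume that $\mathcal N$ is finite and that each $e(N)$ is finite. Choose $k\ge1$ so that $2^k$ exceeds the index of $NN'$ for all distinct $N,N'\in\mathcal N$. Then the last group $G_k$ of a tower of length $k$ contains at most one member of $\mathcal N$.

Fix $N\in\mathcal N$, and write $\Gamma=G/N$. Suppose that $G_0>\dots>G_j$ is a tower with $N\subset G_j$, and set
\[
U_j=L_j\cap V_N(G_j).
\]
We have $U_0=H^1(\Gamma;\Z)$. For $j\ge1$, $U_j$ is the anti-invariant part of $H^1(G_j/N;\Z)$ with respect to the index two inclusion $G_j/N<G_{j-1}/N$. By transfer and (B3), the rank $u_j$ of $U_j$ is given by
\begin{equation}\label{eq:ranks}
u_0=b_1(\Gamma),\qquad u_j=b_1(G_j/N)-b_1(G_{j-1}/N)=2^{j-1}|\chi(\Gamma)|\quad(j\ge1).
\end{equation}
These numbers do not depend on the tower.

The group $U_j$ is the kernel of the restriction $L_j\to\Hom(N,\Z)$, so it is a direct summand of $L_j$. Hence the nonzero elements of $U_j/2U_j$ give $2^{u_j}-1$ distinct extensions of the tower, each with $N\subset G_{j+1}$. Proceeding in this way from $j=0$, we obtain $\prod_{j<k}(2^{u_j}-1)$ towers of length $k$ with $N\subset G_k$. For each of them,
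\[
b_1(G_{k-1})\le e(N)+b_1(G_{k-1}/N)=e(N)+u_0+\dots+u_{k-1}.
\]
Their total weight is therefore at least
\begin{equation}\label{eq:share}
2^{-e(N)}\prod_{j\ge0}\bigl(1-2^{-u_j}\bigr).
\end{equation}

We estimate the product using \eqref{eq:ranks} and the inequality
\[
\prod_{i\ge2}\bigl(1-2^{-2^i}\bigr)\ge 1-\sum_{i\ge1}16^{-i}=\tfrac{14}{15}.
\]
For any base group, $u_0\ge2$ and $u_j\ge 2^{j-1}$, so the product in \eqref{eq:share} is at least $\frac34\cdot\frac12\cdot\frac34\cdot\frac{14}{15}>\frac14$. For a closed surface group, $u_0\ge4$ and $u_j\ge2^j$, so it is at least $\frac{15}{16}\cdot\frac34\cdot\frac{14}{15}>\frac12$. Different members of $\mathcal N$ give disjoint sets of towers, by the choice of $k$. The result now follows from Proposition \ref{prop:weights}.
\end{proof}

Together with Proposition \ref{prop:index} and \eqref{eq:excess}, this yields the following.

\begin{corollary}
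A finitely generated group has at most $2^{b+2}$ fiberings $N$ with $b_1(N)\le b$.
\end{corollary}

Let $\mu(d)$ be the maximum of $\Fib(E)$ over all surface bundles $E$ with $\chi(E)\le4d$.

\begin{theorem}\label{thm:main}
For $d\ge2$ and $n=\lfloor d/2\rfloor$, we have
\[
\frac{2^n}{n+1}\le\mu(d)\le 2^{2d+3}.
\]
In particular, $\log\mu(d)$ is bounded above and below by positive multiples of $d$ for large $d$.
\end{theorem}
\begin{proof}
Suppose that $\chi(E)\le4d$. The fiber genus of any fibering of $E$ is at most $d+1$. By \eqref{eq:excess}, the corresponding subgroup $N$ of $\pi_1(E)$ has $e(N)\le 2d+2$. Proposition \ref{prop:index} and Theorem \ref{thm:kraft} give $\Fib(E)\cdot2^{-(2d+2)}\le2$.

For the lower bound, take $h=2$ and $r=\lfloor n/2\rfloor$ in Section \ref{sec:epi}. By \eqref{eq:euler}, $\chi(E_{n,r})=8n\le4d$, and $\Fib(E_{n,r})=\binom nr\ge2^n/(n+1)$.
\end{proof}

\begin{remark}
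For distinct fiberings of a bundle with $\chi(E)=4d$, the index of $NN'$ is at most $d$. So a fibering is singled out by any of its quotients of order $d+1$. Since $\pi_1(E)$ is generated by $2d+6$ elements, counting cyclic quotients of this order gives the factor $(d+1)^{2d+6}$ of Salter's bound \eqref{eq:salter}. A tower reaches a subgroup of large index in small steps, each using only the cohomology which appeared at the previous step. The weighted count in Proposition \ref{prop:weights} is a form of Kraft's inequality from coding theory. We do not determine the precise growth rate of $\mu(d)$, which lies between $\sqrt2$ and $4$.
\end{remark}

Let $X$ be a compact connected K\"ahler manifold. By a fibration of $X$, we mean a surjective holomorphic map with connected fibers onto a curve of genus at least two, up to isomorphism of the curve. Singular fibers are allowed.

\begin{corollary}
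The manifold $X$ has at most $2^{b+1}$ fibrations whose general f\kern0pt iber $F$ has $b_1(F)\le b$. A minimal surface of general type has at most $2^{3+K_X^2/4}$ fibrations.
\end{corollary}
\begin{proof}
For a fibration $p\colon X\to C$, let $N_p$ be the kernel of $\pi_1(X)\to\pi_1(C)$. If $p'\colon X\to C'$ is a different fibration, then $p'$ is nonconstant on a general fiber $F$ of $p$. So the image of $\pi_1(F)$ has finite index in $\pi_1(C')$, and $N_pN_{p'}$ has finite index in $\pi_1(X)$.

A subgroup $H\supset N_p$ of finite index corresponds to a fibration $X_H\to C_H$ with the same general fiber. The quotient of $H$ by the image of $\pi_1(F)$ is the orbifold fundamental group of the base, see Catanese \cite{Cat03}, and this group has the same first Betti number as $C_H$. Hence $e(N_p)\le b_1(F)$, and Theorem \ref{thm:kraft} applies.

For a minimal surface of general type, with fiber genus $g$ and base genus $h$, one has $K_X^2\ge8(g-1)(h-1)$, see Beauville \cite{Bea}. So we may take $b=2+K_X^2/4$.
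\end{proof}

\begin{remark}
The bundles of Section \ref{sec:epi} are constructed in the smooth category. Our results do not settle Catanese's question \cite{Cat17} of whether a complex surface can have three holomorphic fiberings without singular fibers.
\end{remark}

Now let $X$ be a compact Riemann surface of genus $g\ge2$. A \emph{quotient} of $X$ is a nonconstant holomorphic map $f\colon X\to Y$ with $Y$ of genus at least two, up to isomorphism of $Y$. Equivalently, it is a subfield of $\C(X)$ of genus at least two. By the theorem of de Franchis and Severi, there are finitely many quotients. The excess is infinite when $f$ has degree greater than one, so Theorem \ref{thm:kraft} gives no information. The subspaces attached to the quotients can nevertheless be counted, using the Hermitian product on holomorphic forms.

\begin{theorem}\label{thm:franchis}
A compact Riemann surface of genus $g\ge2$ has at most $2^{14(g-1)}$ quotients.
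\end{theorem}
\begin{proof}
Call a quotient primitive if it corresponds to a maximal proper subfield of $\C(X)$. We first show that there are at most $g\,2^{6(g-1)}$ primitive quotients.

Give $\Omega=H^0(X,K_X)\cong\C^g$ its usual Hermitian product. Let $f\colon X\to Y$ be a primitive quotient, of degree $\delta\ge2$. The subspace $V_f=f^*H^0(Y,K_Y)$ has dimension at least two, and the orthogonal projection onto it is $P_f=\delta^{-1}f^*f_*$. Set
\[
S_f=(\delta P_f-1)/(\delta-1).
\]
This Hermitian operator has eigenvalue $1$ on $V_f$, and eigenvalue $-1/(\delta-1)\in[-1,0)$ on $V_f^\perp$. In particular, $\tr(S_f^2)\le g$.

The reduced curve $\{(x,x')\mid f(x)=f(x')\}$ in $X\times X$ is the union of the diagonal and a curve $C_f$. The latter is a symmetric correspondence of bidegree $(\delta-1,\delta-1)$, which acts on $\Omega$ by $(\delta-1)S_f$. Let $f'$ be a different primitive quotient, of degree $\delta'$. The two subfields generate $\C(X)$, so $(f,f')$ is generically injective, and $C_f$ and $C_{f'}$ have no common component. By the Lefschetz formula,
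\[
0\le C_f\cdot C_{f'}=2(\delta-1)(\delta'-1)\bigl(1-\tr(S_fS_{f'})\bigr).
\]
Thus $\tr(S_fS_{f'})\le1$.

Say that an orthonormal pair $(z_1,z_2)$ in $\Omega$ is close to $f$ if $\|P_fz_i\|^2\ge7/8$ for $i=1,2$. Let $Z$ be the orthogonal projection onto the span of the pair. If the pair is close to $f$, then $\langle S_fz_i,z_i\rangle\ge3/4$, so $\tr(S_fZ)\ge3/2$. Suppose that it is close to $m$ primitive quotients, and let $S$ be the sum of their operators. By the Cauchy--Schwarz inequality,
\[
(3m/2)^2\le\tr(SZ)^2\le\tr(Z^2)\tr(S^2)\le2(mg+m^2).
\]
Hence $m\le8g$.

For a fixed unit vector $w\in\C^k$, a uniformly random unit vector $z$ satisfies $|\langle z,w\rangle|^2\ge7/8$ with probability $8^{-(k-1)}$. Choose $z_1$ uniformly from the unit sphere of $\Omega$, and then $z_2$ uniformly from that of $z_1^\perp$. Since $V_f\cap z_1^\perp\ne0$, the pair is close to a given $f$ with probability at least $8^{-(g-1)}8^{-(g-2)}$. So the number of primitive quotients is at most $8g\cdot8^{2g-3}=g\,2^{6(g-1)}$.

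We finish by induction on $n=g-1$. If $n=1$, the Riemann--Hurwitz formula shows that $X$ is its only quotient. If $n\ge2$, every quotient other than $X$ is a quotient of some primitive quotient $Y$, and $g(Y)-1\le n/2$. So the number of quotients is at most
\[
1+(n+1)\,2^{6n}\,2^{7n}\le2^{14n}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:franchis}
The use of correspondences to bound the number of quotients goes back to Howard and Sommese \cite{HS} and Kani \cite{Kan}, and the separation of the operators $S_f$ is an instance of the idea behind Mumford's gap principle \cite{Mum}. Kani's packing argument gives a bound of size $\exp(O(g^2))$, which Tanabe \cite{Tan} improved to $\exp(O(g\log g))$. Theorem \ref{thm:franchis} removes the logarithm by testing the operators against a $2$-plane. It does not determine the true order of growth, since the lower bound in \cite{Kan} has size only $\exp(c\log^2g)$.
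\end{remark}

\begin{thebibliography}{CFR11}

\bibitem[Ati69]{Ati} M.~F. Atiyah, \emph{The signature of fibre-bundles}, Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969, 73--84.

\bibitem[Bea82]{Bea} A.~Beauville, \emph{L'in\'egalit\'e $p_g\ge 2q-4$ pour les surfaces de type g\'en\'eral}, appendix to a paper of O.~Debarre, Bull. Soc. Math. France \textbf{110} (1982), 343--346.

\bibitem[Cat03]{Cat03} F.~Catanese, \emph{Fibred K\"ahler and quasi-projective groups}, Adv. Geom. (2003), suppl., S13--S27.

\bibitem[Cat17]{Cat17} F.~Catanese, \emph{Kodaira fibrations and beyond: methods for moduli theory}, Jpn. J. Math. \textbf{12} (2017), 91--174.

\bibitem[Che18]{Che} L.~Chen, \emph{The number of fiberings of a surface bundle over a surface}, Algebr. Geom. Topol. \textbf{18} (2018), 2245--2263.

\bibitem[CFR11]{CFR} D.~C. Cohen, M.~Falk, and R.~Randell, \emph{Pure braid groups are not residually free}, arXiv:1106.4602.

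\bibitem[Har85]{Har} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. (2) \textbf{121} (1985), 215--249.

\bibitem[HS83]{HS} A.~Howard and A.~J. Sommese, \emph{On the theorem of de Franchis}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{10} (1983), 429--436.

\bibitem[Joh99]{Joh} F.~E.~A. Johnson, \emph{A rigidity theorem for group extensions}, Arch. Math. (Basel) \textbf{73} (1999), 81--89.

\bibitem[Kan86]{Kan} E.~Kani, \emph{Bounds on the number of non-rational subfields of a function field}, Invent. Math. \textbf{85} (1986), 185--198.

\bibitem[Kod67]{Kod} K.~Kodaira, \emph{A certain type of irregular algebraic surfaces}, J. Analyse Math. \textbf{19} (1967), 207--215.

\bibitem[Mar19]{Mar} D.~Margalit, \emph{Problems, questions, and conjectures about mapping class groups}, Breadth in Contemporary Topology, Proc. Sympos. Pure Math., vol. 102, Amer. Math. Soc., 2019, 157--186.

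\bibitem[Mey73]{Mey} W.~Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. \textbf{201} (1973), 239--264.

\bibitem[Mum65]{Mum} D.~Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965), 1007--1016.

\bibitem[Sal15]{Sal} N.~Salter, \emph{Surface bundles over surfaces with arbitrarily many fiberings}, Geom. Topol. \textbf{19} (2015), 2901--2923.

\bibitem[Tan05]{Tan} M.~Tanabe, \emph{Bounds on the number of holomorphic maps of compact Riemann surfaces}, Proc. Amer. Math. Soc. \textbf{133} (2005), 3057--3064.

\end{thebibliography}

\end{document}
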